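# Waves Can Destroy Shearlet Sparsity: Sharp $L^p$ Estimates in Smooth Domains and Rough Media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shearlets and curvelets locate the wavefront set, and the wave equation in a smooth medium transports them along rays. The same parabolic decomposition underlies the theorem of Seeger, Sogge and Stein, by which a wave in $n$ dimensions loses at most $(n-1)|1/p-1/2|$ derivatives in $L^p$ at a fixed time. This exponent is also known outside strictly convex obstacles and, for $n\le3$, for $C^{1,1}$ coefficients. We show that it fails for general smooth boundaries, by the largest possible amount. For every $n\ge2$ there is a bounded $C^\infty$ domain on which the loss equals $n|1/p-1/2|$, for all $1<p<\infty$ and all small nonzero times, with Dirichlet or Neumann conditions. The same happens in $\mathbb R^n$ for a metric that is $C^{1,\alpha}$ for every $\alpha<1$. In the planar examples, a wave carried by $K$ shearlets evolves into one that needs almost $K^3$. The proofs use cascades of small dispersing mirrors and lenses.

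## 1 Introduction

### 1.1 Previous work and notation

A shearlet or curvelet of frequency $\lambda$ has width $\lambda^{-1}$ and length $\lambda^{-1/2}$. Two properties of these atoms account for much of their use.

The first is that the decay of the coefficients locates the wavefront set. Kutyniok and Labate [15] proved this for band-limited shearlets, and Grohs [6] for general windows with vanishing moments.

The second is that the wave equation moves each atom along a ray without spreading it. In a smooth medium, the matrix of the propagator is bounded on $\ell^p$ for every $p>0$. This is due to Candès and Demanet [2], following Smith [21]; see Guo and Labate [8] for shearlets. The extension of such sparsity results to general windows is one of the closing questions of [6]. The theory of parabolic molecules [7] has since shown that the window plays no essential role.

The medium is a different matter, since in applications it has boundaries and rough coefficients. In every smooth domain the wavefront set still propagates along generalized rays [16]. We ask whether the quantitative theory survives as well. The following quantity tests this without reference to a frame.

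**Definition 1.1.** Let $L\ge0$ be a Laplacian in dimension $n$, and let $1<p<\infty$. The *loss* of the wave group at time $t$ is
$$\sigma_p(L,t)=\inf\{s\ge0:\ (1+L)^{-s/2}e^{it\sqrt L}\text{ is bounded on }L^p\}.$$

Gaussian upper bounds for the heat kernel imply
$$\sigma_p(L,t)\le n\,|1/p-1/2|,\tag{1.1}$$
see the appendix. This bound uses no geometry. It holds, for instance, for the Dirichlet Laplacian of an arbitrary open set. In Euclidean space the true value for $t\neq0$ is smaller [17, 18], namely
$$(n-1)\,|1/p-1/2|.\tag{1.2}$$

Seeger, Sogge and Stein [19] proved the upper bound (1.2) on all closed smooth manifolds, by means of the parabolic decomposition. Smith and Sogge [23] proved it outside strictly convex obstacles. Using Smith's parametrix [22] and the Hardy spaces for Fourier integral operators [21, 11], Hassell and Rozendaal [12] obtained it for $C^{1,1}$ coefficients. Their result covers all $p$ if $n\le3$, and a range of $p$ around $2$ otherwise. Frey and Portal [5] treated Lipschitz coefficients with a special structure.

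For general smooth boundaries, and for general coefficients below $C^{1,1}$, we know of no earlier result that decides between (1.1) and (1.2). The counterexamples in [14] and [24] concern the Strichartz estimates, which are a different family of inequalities.

**Notation.** We write $x=(x',x'')$ with $x'=(x_1,x_2)$ and $x''\in\mathbb R^{n-2}$. If $n=2$, all factors involving $x''$ are omitted. Functions on a domain are extended by zero when their Fourier transforms or frame coefficients are taken.

### 1.2 Contributions

In both situations the bound (1.1) cannot be improved.

**Theorem 1.2 (Smooth domains).** Let $n\ge2$. Let $\Omega_0\subset\mathbb R^n$ be a smooth domain, either bounded or the exterior of a compact convex set, whose boundary contains an open piece of a hyperplane. There is $t_0>0$ with the following property. An arbitrarily $C^\infty$-small deformation of that piece produces a $C^\infty$ domain whose Dirichlet and Neumann Laplacians both satisfy
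$$\sigma_p(L,t)=n\,|1/p-1/2|\qquad\text{for all }1<p<\infty,\quad 0<|t|\le t_0.$$
In the exterior case this holds for all $t\ne0$.

**Theorem 1.3 (Rough media).** For every $n\ge2$ there is a metric $g$ on $\mathbb R^n$, Euclidean outside a compact set and of class $C^{1,\alpha}$ for every $\alpha<1$, such that
$$\sigma_p(-\Delta_g,t)=n\,|1/p-1/2|\qquad\text{for all }1<p<\infty,\quad t\ne0.$$
If $n=2$, then $\Delta_g=c(x)^2\Delta$ with a speed $c$ that is smooth away from one point.

Thus the regularity assumed in [12] is optimal on the Hölder scale. Below $C^{1,1}$ the loss jumps at once to its maximum. For Strichartz estimates, by contrast, the additional loss tends to zero as $\alpha\to1$ [24].

For the consequence on sparsity, let $(\psi_\ell)$ be a Parseval frame of $L^2(\mathbb R^2)$ whose elements have scales $a_\ell\in\{1,\frac12,\frac14,\dots\}$. We assume that $\hat\psi_\ell$ is supported in $|\xi|\le C/a_\ell$, and also in $|\xi|\ge c/a_\ell$ if $a_\ell<1$. We further assume
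$$\|\psi_\ell\|_1\le Ca_\ell^{3/4},\qquad \sum_{a_\ell=a}|\psi_\ell(x)|\le Ca^{-5/4}.\tag{1.3}$$
The usual smooth band-limited Parseval frames of shearlets and curvelets have these properties.

**Theorem 1.4 (Loss of sparsity).** Let $n=2$, and let $L$ and $t$ be as in Theorem 1.2 or 1.3. There are numbers $\lambda_N\to\infty$ and solutions $u_N$ of $\partial_t^2u+Lu=0$, with data in $C_c^\infty$ and $\|\partial_tu_N(t)\|_2\to1$, such that for every $\varepsilon>0$:

1. The frame coefficients of $\nabla u_N(0)$ and $\partial_tu_N(0)$ have $\ell^1$-norm at most $\lambda_N^{1/4+o(1)}$. If the $\lambda_N^{1/2+\varepsilon}$ largest are removed, the rest tend to zero in $\ell^2$.
2. The $\lambda_N^{3/2-\varepsilon}$ largest frame coefficients of $\partial_tu_N(t)$ tend to zero in $\ell^2$.

The propagator of $(\nabla u,\partial_tu)$ is unbounded in the $\ell^p$-norm of the coefficients for every $1\le p<2$.

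The mechanism is the following. In a smooth medium, a point source of frequency $\lambda$ produces a shell of thickness $1/\lambda$, and this thinness is the reason for the factor $n-1$. We send a narrow part of the shell onto a mirror made of about $k$ small convex facets. Each facet returns a beam as wide as the original one. After $m$ reflections there are about $k^m$ shells, which nearly fill a volume when $k^m$ is close to $\lambda$.

The mirror is small in $C^N$ if the beam grazes it at an angle $\theta=k^{-2N}$. The essential point is that the small angle costs only a fixed power of $\theta$, *independent of the number of reflections*. For $m=N^2$ this cost is $\lambda^{O(1/N)}$.

Several ingredients are borrowed. Dispersing billiards go back to Sinai [20]. Geometric optics along many expanding trajectories is used by Ikawa [13] and Anantharaman [1]. Our count of overlapping shells is a form of Córdoba's argument [3]. Boundary features accumulating at an infinitely flat point appear in Taylor's example of branching rays [25].

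**Outline.** Section 2 constructs the cascades and studies their rays. Section 3 constructs waves in them. Section 4 proves Theorems 1.2 and 1.3, and Section 5 proves Theorem 1.4. The appendix treats the Neumann condition and (1.1).

## 2 Two cascades

In Sections 2 and 3 we fix an integer $N\ge4$, put $m=N^2$, and fix $T\ge m+1$. The parameter $k$ is large, and
$$\theta=k^{-2N}.$$
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $n,N,T$ and on orders of differentiation, but not on $k$. We write $X\lessapprox Y$ if $X\lesssim\theta^{-C}Y$ with an exponent $C$ that **depends only on $n$**.

A function is *of class $\mathcal S$* if its derivatives of order $\nu$ are $O(k^\nu)$ for all $\nu\ge0$. This class is stable under products, under $k^{-1}\partial$, and under application of fixed smooth functions. It is also stable under substitutions whose derivative is of class $\mathcal S$.

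We use the scaled height $y=x_2/\theta$, and the *slope* of a ray means $q=dy/dx_1$. All rays start at the source $O=(0,\theta)$ with slope $q_0\in(1-\varepsilon_0,1+\varepsilon_0)$. The number $\varepsilon_0=\varepsilon_0(m)<1$ is chosen below.

### 2.1 The profile

Let $\Psi$ be the convolution of $k\operatorname{dist}(w,k^{-1}\mathbb Z)^2$ with an even smooth mollifier supported in $[-k^{-2},k^{-2}]$. Then
$$0\le\Psi\le\frac1{4k},\qquad|\Psi'|\le1,\qquad|\Psi^{(\nu)}|\lesssim k^{2\nu-2}\quad(\nu\ge1).$$
The *facets* are the intervals
$$J_i=\{w:\ |w-i/k|<(2k)^{-1}-k^{-3/2}\},\qquad i\in\mathbb Z.$$
Within distance $\frac12k^{-3/2}$ of $J_i$ we have $\Psi(w)=k(w-i/k)^2+\text{const}$.

Fix a $1/k$-periodic cutoff $0\le\chi\le1$ supported in the union of the facets. We choose it so that $|\chi^{(\nu)}|\lesssim k^{2\nu}$ and so that $\{\chi\neq1\}$ has density $O(k^{-1/2})$.

### 2.2 Mirrors

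Let $\zeta\in C_c^\infty(\frac14,m+\frac12)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $[\frac12,m+\frac14]$. The *mirror cascade* is the domain $\{x_2>\theta Y(x_1)\}$, where
$$Y(w)=\zeta(w)\big(1+w^2-\varepsilon_0\Psi(w)\big).$$
We have
$$\|\theta Y\|_{C^N}\lesssim k^{-2}.\tag{2.1}$$
The incoming slope $q_-$ and the outgoing slope $q_+$ at a reflection satisfy $\arctan\theta q_+=2\arctan\theta Y'-\arctan\theta q_-$. Hence
$$q_+=2Y'-q_-+\theta^2H(\theta,Y',q_-)\tag{2.2}$$
with $H$ smooth.

Set $\varepsilon_0=\theta=0$ in the formulas for $Y$ and $q_+$. The ray of initial slope $1$ is then the polygon through the points $(j,1+j^2)$, with slope $2j+1$ after the $j$-th vertex. It meets the graph of $Y$ transversally at $j=1,\dots,m$ and lies strictly above it elsewhere.

The actual $Y$ differs from this limit by $O(\varepsilon_0)$ in $C^1$, uniformly in $k$. We can therefore fix $\varepsilon_0$ so that, for large $k$, every ray has exactly $m$ reflections. Their abscissas $w_j$ and outgoing slopes $q_j$ satisfy $|w_j-j|\le\frac1{100}$ and
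$$Y'(w)-q_{j-1}\ge\tfrac12,\qquad q_j-Y'(w)\ge\tfrac12\qquad\text{for }|w-j|\le\tfrac1{100}.\tag{2.3}$$
After the last reflection the ray rises and stays in $\{y\ge1\}$. We call the $j$-th reflection *station $j$*, and $w_j$ the *position* of the ray there.

### 2.3 Lenses

Let $\eta\in C_c^\infty(0,1)$ be nonnegative with integral $1$, and let $\tilde\zeta\in C_c^\infty(\mathbb R)$ equal $1$ on $[-4m^2,4m^2]$. The *lens cascade* is the plane with the metric $e^{2\omega}|dx'|^2$, where
$$\omega=\theta^2k^2\,\tilde\zeta(y)\,\Psi(y)\sum_{j=1}^m\eta\big(k^2(x_1-j)\big).$$
We have $\|\omega\|_{C^1}\lesssim\theta k^2$ and $\|\omega\|_{C^2}\lesssim k^4$. Interpolation gives
$$\|\omega\|_{C^{1,\,1-3/N}}\lesssim\theta^{3/N}k^4=k^{-2}.\tag{2.4}$$

A geodesic written as a graph satisfies $\ddot x_2=(1+\dot x_2^2)(\partial_2\omega-\dot x_2\partial_1\omega)$. In the $j$-th lens, with $\tau=k^2(x_1-j)\in[0,1]$, this becomes
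$$\frac{dy}{d\tau}=k^{-2}q,\qquad\frac{dq}{d\tau}=(1+\theta^2q^2)\big(\eta(\tau)\Psi'(y)-\theta^2k^2q\,\eta'(\tau)\Psi(y)\big).\tag{2.5}$$
Each lens changes the slope by at most $2$ and the height by $O(k^{-2})$. In particular, the rays meet the lenses only where $\tilde\zeta=1$. Here *station $j$* is the $j$-th lens. The *position* $w_j$ is the height $y$ at $x_1=j$, and $q_j$ is the slope after the lens.

Suppose that $w_j\in J_i$, and put $z=ky-i$. Throughout the lens, $\Psi'=2z$ and $k\Psi=z^2+\text{const}$. In the variables $(z,q)$, the system (2.5) is an $O(1/k)$ perturbation, in every $C^\nu$, of $\dot z=0$, $\dot q=2z\eta$. Therefore
$$z(\tau)=z(0)+O(k^{-1}),\qquad q(\tau)=q(0)+2z(0)\int_0^\tau\eta+O(k^{-1}).\tag{2.6}$$
These error bounds hold for all derivatives in $\tau$, $z(0)$ and $q(0)$.

### 2.4 Beams

The following definitions apply to both cascades. For a word $\beta=(i_1,\dots,i_j)$, the *beam* $\beta$ consists of the rays with $w_l\in J_{i_l}$ for $l=1,\dots,j$. Let $\mathcal B_j$ be the set of nonempty beams of length $j$. Positions are bounded, so each letter takes $O(k)$ values and $\#\mathcal B_j\lesssim k^j$.

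The empty word denotes the beam of all rays. For it, station $0$ is the source and we put $w_0=(q_0-1)/k$.

**Lemma 2.1.** Let $0\le j\le m$ and $\beta\in\mathcal B_j$.

(a) The position $w=w_j$ parametrizes the rays of $\beta$ and ranges over an open interval $I_\beta$. From their arrival at station $j$ to their arrival at station $j+1$, or to $x_1=T+1$ if $j=m$, they are graphs $y=y_\beta(w,x_1)$. If $j\ge1$, then $|\partial_wy_\beta|\gtrsim1$, and the derivatives of $y_\beta$ of order $\nu$ are $O(k^{2\nu})$.

(b) If $j<m$, the map $w_j\mapsto w_{j+1}$ is strictly monotone on $I_\beta$. Its inverse $P_\beta$ satisfies $|P_\beta'|\asymp k^{-1}$, and $kP_\beta'$ is of class $\mathcal S$ on each facet.

*Proof.* We add the following statement to the induction. In the free flight after station $j$,
$$y_\beta=b(w)+q(w)x_1,\qquad b,q\in\mathcal S,\qquad|\partial_wy_\beta|\asymp k\ \text{ for }x_1\ge j+\tfrac14.\tag{2.7}$$
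For $j=0$ this holds with $b=1$ and $q=1+kw$.

Assume (2.7). The next position $\tilde w$ solves $G(w,\tilde w)=0$, where
$$G=b(w)+q(w)\tilde w-Y(\tilde w)\quad\text{or}\quad G=b(w)+q(w)(j+1)-\tilde w$$
for mirrors and lenses respectively. By (2.3) and (2.7), $|\partial_{\tilde w}G|\asymp1$ and $|\partial_wG|\asymp k$. Thus the map is monotone, and
$$kP_\beta'(\tilde w)=-\frac{\partial_{\tilde w}G}{k^{-1}\partial_wG}\big(P_\beta(\tilde w),\tilde w\big)$$
has modulus $\asymp1$. For $\tilde w$ in a facet, the quotient is of class $\mathcal S$ in its two arguments. Repeated differentiation of the identity proves (b).

The parameter set of a child $\beta i$ is the intersection of $J_i$ with the image of $I_\beta$, so it is an open interval. Rename its parameter $w$. The incoming slope $q_-=q\circ P_\beta$ is of class $\mathcal S$, and $|q_-'|\lesssim1$.

For a mirror, $Y''=2-2\varepsilon_0k$ on the facet. By (2.2), $q_+\in\mathcal S$ and $q_+'=-4\varepsilon_0k+O(1)$. The reflected rays are $y=Y(w)+q_+(w)(x_1-w)$, so
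$$\partial_wy=(Y'-q_+)+q_+'(x_1-w).$$
The first term is at most $-\frac12$, and the second is nonpositive.

For a lens, we apply (2.6) with $z(0)=kw-i$ and $q(0)=q_-(w)$. Inside the lens this gives $\partial_wy=1+O(k^{-1})$. The exit height and exit slope are of class $\mathcal S$, and $q_+'=2k+O(1)$. So $\partial_wy$ increases at a rate $\asymp k$ after the lens.

In both cases (a) and (2.7) follow for the child. ∎

**Lemma 2.2 (Separation).** Let $\beta\ne\tilde\beta$ belong to $\mathcal B_j$, and let $i$ be the last index at which these words differ. Suppose that a ray of $\beta$ and a ray of $\tilde\beta$ meet in the free flight after station $j$. Then
$$|q_j-\tilde q_j|\gtrsim k^{\,i-j-2}.$$

*Proof.* Write the two rays after station $l$ as $y=b_l+q_lx_1$ and $y=\tilde b_l+\tilde q_lx_1$. Put $d_l=|b_l-\tilde b_l|+|q_l-\tilde q_l|$. Since the last two lines meet at a bounded abscissa, $d_j\lesssim|q_j-\tilde q_j|$.

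The points at which the rays leave station $l$ differ by $O(d_l)$ in the coordinates $(x_1,y)$. For mirrors this follows from (2.3), and for lenses it is immediate. If $l>i$, both rays use the same facet. Then (2.2), or the backward flow of (2.5), gives $d_{l-1}\lesssim kd_l$.

At station $i$ the rays use different facets, so their exit points are at least $k^{-2}$ apart. Hence $k^{-2}\lesssim d_i\lesssim k^{j-i}|q_j-\tilde q_j|$. ∎

## 3 Waves in a cascade

We take the product of a cascade with Euclidean $\mathbb R^{n-2}$, and put $\omega=0$ for mirrors. The Laplacian is then $\Delta_g=e^{-2\omega}\Delta_{x'}+\Delta_{x''}$. Let $\Box=\partial_t^2-\Delta_g$. The frequency $\lambda\ge k^m/\theta$ will be fixed in Section 3.3.

### 3.1 Phases and amplitudes

Let $R_\beta$ be the planar region covered by the graphs in Lemma 2.1(a). Each of its points, other than the source, lies on exactly one of these graphs. Let $\phi_\beta(x')$ be the length of that ray from $O$ to $x'$. By the first variation of length,
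$$\nabla\phi_\beta=e^{\omega}\frac{(1,\theta q)}{\sqrt{1+\theta^2q^2}},\qquad q=\partial_{x_1}y_\beta.$$
Also $\phi_\beta=x_1+O(\theta)$.

Fix a real $\mu_*\in C_c^\infty(-\varepsilon_0,\varepsilon_0)$ with $\int\mu_*^2=1$. Define $\mu_\beta\in C_c^\infty(I_\beta)$ recursively by
$$\mu_\emptyset(w)=k^{1/2}\mu_*(kw),\qquad\mu_{\beta i}=\chi\cdot(\mu_\beta\circ P_\beta)\,|P_\beta'|^{1/2}.$$
The measure $\mu_\beta^2\,dw$ describes the energy carried by the rays. At each station we discard the part that arrives near the junctions of the facets. Lemma 2.1(b) gives, by induction,
$$|\mu_\beta^{(\nu)}|\lesssim k^{(1-j)/2}\,k^{2\nu},\qquad\beta\in\mathcal B_j.\tag{3.1}$$
The discarded part is small. Substituting $w=P_\beta(w_{j+1})$, we find
$$\sum_{\beta\in\mathcal B_j}\int\big(1-\chi(w_{j+1})^2\big)\mu_\beta(w)^2\,dw\lesssim k^j\cdot k^{1-j}\cdot k^{-1}\cdot k^{-1/2}=k^{-1/2}.\tag{3.2}$$
In particular, $\sum_{\beta\in\mathcal B_m}\int\mu_\beta^2=1-O(k^{-1/2})$.

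On $R_\beta$ define the amplitudes
$$a_\beta=\frac{\mu_\beta(w)}{(\theta\,|\partial_wy_\beta|\,\partial_1\phi_\beta)^{1/2}},\qquad a_\beta^\flat=\chi(w_{j+1})\,a_\beta.$$
Here $w$ and $w_{j+1}$ are the positions of the ray through the given point, and $a_\beta^\flat$ is used only for $j<m$.

The flux of $a_\beta^2\nabla\phi_\beta$ between two neighbouring rays is $\mu_\beta^2\,dw$ on every vertical line. Hence $a_\beta$, and likewise $a_\beta^\flat$, solves the transport equation
$$2\nabla\phi_\beta\cdot\nabla a+a\,\Delta\phi_\beta=0.$$

At station $j+1$, at positions in $J_i$, we have
$$\phi_{\beta i}=\phi_\beta,\qquad a_{\beta i}=a_\beta^\flat.\tag{3.3}$$
Indeed, the two fluxes through the station agree by the definition of $\mu_{\beta i}$, and the normal derivatives of the phases have equal modulus. For a lens, $\phi_{\beta i}$ and $a_{\beta i}$ are the smooth continuations of $\phi_\beta$ and $a_\beta^\flat$.

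By Lemma 2.1, (3.1) and the inverse function theorem,
$$|\partial^\alpha a_\beta|+|\partial^\alpha a_\beta^\flat|\lessapprox k^{-j/2},\qquad|\partial^\alpha\nabla\phi_\beta|\lessapprox1\qquad(|\alpha|\le3).\tag{3.4}$$
For $j=0$ we assert this where $x_1\ge\frac14$. The exponent of $\theta$ in (3.4) does not depend on $j$ or $N$. The reason is that the costs of differentiation in Lemma 2.1 and (3.1) are the same for every $j$, and $k\le\theta^{-1}$.

Fix real functions $F\in C_c^\infty(-1,1)$ and $\rho\in C_c^\infty(\{|z|<1\})$, $z\in\mathbb R^{n-2}$, with $\int F'^2=\int\rho^2=1$. Let $a$ be $a_\beta$, $a_\beta^\flat$ or their difference. Define
$$\Phi=(\phi_\beta^2+|x''|^2)^{1/2},\qquad W=(\theta\phi_\beta)^{-(n-2)/2}\rho\Big(\frac{x''}{\theta\phi_\beta}\Big),\qquad A=aW,$$
and the *pulse*
$$[a](t,x)=\lambda^{-1/2}A(x)\,F\big(\lambda(t-\Phi(x))\big).$$

We have $|\nabla\Phi|_g=1$. As a function of $(\phi_\beta,x'')\in\mathbb R^{n-1}$, the quotient $W^2/\Phi$ is homogeneous of degree $1-n$. The vector field $(W^2/\Phi)(\phi_\beta,x'')$ is therefore divergence free in these variables. Together with the planar transport equation, this gives $2\langle\nabla\Phi,\nabla A\rangle_g+A\Delta_g\Phi=0$. Consequently
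$$\Box[a]=-\lambda^{-1/2}(\Delta_gA)\,F\big(\lambda(t-\Phi)\big).\tag{3.5}$$

At time $t$ the pulse is supported in
$$E_\beta(t)=\{x:\ x'\in R_\beta,\ |x''|\le\theta\phi_\beta,\ |t-\Phi|\le1/\lambda\}.$$
This set has volume $O(1/\lambda)$, and on it $x_1=t+O(\theta)$.

We call $t$ a *free time* for $\mathcal B_j$ if $j<m$ and $t=j+\frac12$, or if $j=m$ and $m+\frac12\le t\le T+\frac12$. At a free time the pulses lie in the Euclidean region, away from the boundary.

In that region $a^2dx'=\mu^2\,dw\,d\phi_\beta$, where $\mu$ is the numerator of $a$. Substituting $x''=\theta\phi_\beta z$, we obtain at free times
$$\|\partial_t[a]\|_2^2=(1+O(\theta^2))\int\mu^2dw,\qquad\|\lambda[a]\|_2^2\lesssim\int\mu^2dw.\tag{3.6}$$

### 3.2 Overlaps

**Lemma 3.1.** Let $t$ be a free time for $\mathcal B_j$, and let $M=\sum_{\beta\in\mathcal B_j}\mathbf 1_{E_\beta(t)}$. Then
$$\int M(M-1)\,dx\lessapprox k^{2j}\lambda^{-2}.$$
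Consequently, if $h_\beta$ is supported in $E_\beta(t)$ and $|h_\beta|\lessapprox\lambda^{1/2}k^{-j/2}$, then
$$\int_{\{M\ge2\}}\Big(\sum_\beta|h_\beta|\Big)^2dx\lessapprox\frac{k^m}{\lambda}.\tag{3.7}$$

*Proof.* Let $\beta\ne\tilde\beta$ differ for the last time at index $i$, and fix $x''$. On $E_\beta(t)\cap E_{\tilde\beta}(t)$, both planar phases lie in one interval $\mathcal I$ of length at most $3/\lambda$.

Consider a level curve $\Gamma=\{\phi_\beta=\tau\}$ with $\tau\in\mathcal I$. It is parametrized by $I_\beta$, lies in the strip $x_1=t+O(\theta)$, and has a tangent within angle $O(\theta)$ of the vertical. In this strip, $R_{\tilde\beta}$ is the region between two straight lines within angle $O(\theta)$ of the horizontal. Thus $\Gamma\cap R_{\tilde\beta}$ is connected.

Along this arc, the derivative of $\phi_{\tilde\beta}$ with respect to length is, up to sign, the sine of the angle between the two rays. By Lemma 2.2 its modulus is $\gtrsim\theta k^{i-j-2}$, and by continuity its sign is constant. So the part of $\Gamma$ on which $\phi_{\tilde\beta}\in\mathcal I$ has length $\lessapprox k^{j-i}/\lambda$. The coarea formula and integration in $x''$ give
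$$|E_\beta(t)\cap E_{\tilde\beta}(t)|\lessapprox k^{j-i}\lambda^{-2}.$$

For a given $i$ there are $O(k^{2i}k^{j-i})$ such pairs. Summation proves the first claim. The second follows because $M^2\le2M(M-1)$ when $M\ge2$. ∎

### 3.3 The solution

Put $r=k^{-m}$. In the next statement, $L$ is the Dirichlet or Neumann Laplacian of a smooth domain, or the Laplacian of a metric. We assume only that the domain or metric agrees with the corresponding cascade near the sets
$$\{x:\ x'\in R_\beta,\ |x''|\le\theta(T+2)\}.$$

**Proposition 3.2.** There is $B=B(n)$ such that the following holds for $\lambda=k^m\theta^{-B}$. There are real smooth functions $f_0,f_1$, supported within distance $2r$ of the source, with
$$\lambda|\partial^\alpha f_0|+|\partial^\alpha f_1|\lesssim\lambda^{n/2+|\alpha|}\qquad\text{for all }\alpha.\tag{3.8}$$
Let $u$ solve $\partial_t^2u+Lu=0$ with data $(f_0,f_1)$. For every $t\in[m+1,T]$ there is a real function $h$ with
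$$\|\partial_tu(t)-h\|_2=o(1),\qquad\|h\|_2=1+o(1),\qquad\|h\|_\infty\lessapprox1,\qquad\|\hat h\|_{L^2(|\xi|\le\theta\lambda)}=o(1).\tag{3.9}$$
The terms $o(1)$ tend to zero as $k\to\infty$, uniformly in $t$ and in $L$.

*Proof.* We treat lenses and Dirichlet mirrors here, and Neumann mirrors in the appendix. Put $\varsigma=1$ for lenses and $\varsigma=-1$ for Dirichlet mirrors.

Define $U=[a_\emptyset]$ for $r\le t<\frac12$. For $0\le j<m$ and $j+\frac12\le t<j+\frac32$, define
$$U=\varsigma^j\sum_{\beta\in\mathcal B_j}[a_\beta^\flat]+\varsigma^{j+1}\sum_{\beta\in\mathcal B_{j+1}}[a_\beta].$$
For $j=m-1$ we use this formula up to $t=T+\frac12$. Each pulse is extended by zero outside its region.

During each of these time intervals, the pulses meet station $j+1$ and no other. For mirrors, $U$ is smooth up to the boundary and vanishes on it by (3.3). For lenses, the two sums join smoothly across $x_1=j+1$. Thus, on each time interval, $U$ is a smooth function with values in the domain of $L$.

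We set $(f_0,f_1)=(U(r),\partial_tU(r))$. The amplitude $A_\emptyset=a_\emptyset W$ is homogeneous of degree $-(n-1)/2$ about the source, and it is supported in a cone of aperture $O(\theta)$. At distance $R$ from the source,
$$|\partial^\alpha A_\emptyset|\lesssim(\theta R)^{-(n-1)/2-|\alpha|}.\tag{3.10}$$
Since $\theta r\lambda\ge1$, this proves (3.8).

We now compare $u(t)$ with $U(t+r)$. Two errors occur.

*The residual.* By (3.4) and (3.5), a pulse in $\mathcal B_j$ contributes $\lessapprox k^{-j/2}/\lambda$ to $\|\Box U(t)\|_2$ when $t\ge\frac12$. The triangle inequality over all beams gives $\|\Box U(t)\|_2\lessapprox k^m/\lambda$.

For $r\le t<\frac12$, the support of $U$ has volume $O(t^{n-1}/\lambda)$. Then (3.10) gives $\|\Box U(t)\|_2\lessapprox\lambda^{-1}t^{-2}$. Since $1/r=k^m$, we conclude that
$$\int_r^{T+1/2}\|\Box U(t)\|_2\,dt\lessapprox k^m/\lambda,$$
where the integral is taken separately over the time intervals above.

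*The jumps.* At $t=j+\frac12$, the Cauchy data of $U$ jump by those of $\pm D$, where $D=\sum_{\beta\in\mathcal B_j}[a_\beta-a_\beta^\flat]$. Put $h_\beta=\partial_t[a_\beta-a_\beta^\flat]$. Then
$$|\partial_tD|+|\nabla D|\le2\sum_\beta|h_\beta|+e.$$
Here $e$ collects the terms in which the gradient falls on an amplitude. As for the residual, $\|e\|_2\lessapprox k^m/\lambda$.

On $\{M\le1\}$ we have $(\sum|h_\beta|)^2=\sum h_\beta^2$. By (3.6) and (3.2), the integral of the last sum is $O(k^{-1/2})$. On $\{M\ge2\}$ we use (3.7).

All exponents of $\theta$ so far depend only on $n$. We choose $B$ so large that every error of the form $\lessapprox(k^m/\lambda)^{1/2}$ tends to zero. The energy inequality for $L$, applied on the $m+1$ time intervals, now yields
$$\|\partial_tu(t)-\partial_tU(t+r)\|_2=o(1).$$
This argument uses no information about $L$ away from the beams.

*The final wave.* At the free time $t+r$ we have $\partial_tU=\sum_{\beta\in\mathcal B_m}h_\beta$, now with $h_\beta=\varsigma^m\partial_t[a_\beta]$. Put
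$$h=\mathbf 1_{\{M=1\}}\,\partial_tU.$$
By (3.7), $\|h-\partial_tU\|_2=o(1)$. By (3.6) and (3.2), $\sum\|h_\beta\|_2^2=1+o(1)$. Using (3.7) again, we get $\|h\|_2=1+o(1)$. At most one pulse contributes to $h$ at each point, so
$$\|h\|_\infty\lessapprox\lambda^{1/2}k^{-m/2}=\theta^{-B/2}.$$

Finally, $\partial_1\Phi=1+O(\theta^2)$ on every pulse. The same estimates therefore give $\|\partial_tU+\partial_1U\|_2=o(1)$ and $\|U\|_2\lesssim1/\lambda$. On $\{|\xi|\le\theta\lambda\}$, the Fourier transform of $\partial_1U$ has $L^2$-norm $O(\theta)$. This proves the last assertion in (3.9). ∎

## 4 Loss of derivatives

We place infinitely many cascades in one domain or one medium. For $N\ge N_0$, dilate the $N$-th cascade by
$$\delta_N=2^{-N}/(N^2+1).$$
Take $T=N/\delta_N$, except for a bounded domain, where we take $T=t_0/\delta_N$. After dilation, Proposition 3.2 applies at all times from $2^{-N}$ to $N$, respectively to $t_0$. The parameters $k=k_N$ are chosen successively, each as large as required below.

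**The domain.** Choose coordinates and $t_0$ so that $\Omega_0$ coincides with $\{x_2>0\}$ in the ball of radius $4t_0$ about the origin. Let $0\le\kappa(x'')\le1$ be a smooth cutoff that equals $1$ for $|x''|\le t_0$ and vanishes for $|x''|\ge2t_0$. Put
$$\gamma_N(x_1)=\delta_N\theta_NY_N\Big(\frac{x_1+2^{1-N}}{\delta_N}\Big).$$
This function is supported in $(-2^{1-N},-2^{-N})$. By (2.1), we can arrange that
$$\|\gamma_N\|_{C^N}\le2^{-N},\qquad\sup\gamma_N\le\tfrac12\delta_{N'}\theta_{N'}\quad\text{for }N_0\le N'<N.$$

Replace the flat piece by the graph
$$x_2=\kappa(x'')\sum_{N\ge N_0}\gamma_N(x_1).$$
The new boundary is $C^\infty$, and it tends to the old one in $C^\infty$ as $N_0\to\infty$.

The beams of cascade $N$ move to the right, so they never meet an earlier cascade. They leave their own cascade in $\{x_2\ge\delta_N\theta_N\}$ and pass above all later ones. For large $k_N$ they stay in $|x''|<t_0$. In the bounded case they also stay in the coordinate ball. In the exterior case $\Omega_0$ contains $\{x_2>0\}$, so nothing else obstructs them. Proposition 3.2 therefore applies for every $N$.

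**The medium.** Translate the dilated $N$-th lens cascade by $2^{-N}$ in the $x_2$-direction, and call its conformal exponent $\omega_N$. For large $k_N$, the support of $\omega_N$ and all its beams lie in the strip $|x_2-2^{-N}|\le2^{-N-2}$. These strips are disjoint. By (2.4), we can also arrange that $\|\omega_N\|_{C^{1,1-3/N}}\le2^{-N}$.

Let $\kappa\in C_c^\infty(\mathbb R^{n-2})$ equal $1$ near $0$, and put
$$g=\exp\Big(2\kappa(x'')\sum_N\omega_N(x')\Big)|dx'|^2+|dx''|^2.$$
This metric is $C^{1,\alpha}$ for every $\alpha<1$. It is Euclidean outside a compact set and smooth away from $\{x'=0\}$. Again Proposition 3.2 applies for every $N$, once $k_N$ is large.

**The solutions.** Let $u_N$ be the solution from Proposition 3.2, dilated and normalized so that the $L^2$-norm of its time derivative is preserved. Let $(f_{0,N},f_{1,N})$ be its data and $\lambda_N$ its frequency parameter. Since $\lambda_N\ge k_N^{N^2}$,
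$$\theta_N^{-1}\le\lambda_N^{2/N}.$$
Thus a factor $\theta_N^{-C}$, with $C$ depending only on $n$, is $\lambda_N^{o(1)}$ as $N\to\infty$. In particular $r=\lambda_N^{-1+o(1)}$.

We take $k_N$ so large that the implied constants are at most $\lambda_N^{1/N}$, including the powers of $\delta_N$ and the constants in (3.8) for $|\alpha|\le N$. We also require the errors in (3.9) to be at most $1/N$. Then, for every fixed $\alpha$ and $1\le p\le2$,
$$\lambda_N\|\partial^\alpha f_{0,N}\|_p+\|\partial^\alpha f_{1,N}\|_p\le\lambda_N^{|\alpha|-n(1/p-1/2)+o(1)}.\tag{4.1}$$
For every fixed $t>0$ allowed in the theorems, there are functions $h_N$ with
$$\|\partial_tu_N(t)-h_N\|_2\to0,\qquad\|h_N\|_2\to1,\qquad\|h_N\|_\infty\le\lambda_N^{o(1)}.\tag{4.2}$$
Moreover, $\hat h_N$ tends to zero in $L^2$ on a ball of radius $\lambda_N^{1-o(1)}$ about the origin.

*Proof of Theorems 1.2 and 1.3.* The upper bound is (1.1). Complex conjugation and duality show that $\sigma_p(L,t)$ is unchanged under $t\mapsto-t$ and $p\mapsto p'$. It therefore suffices to treat $t>0$ and $1<p<2$.

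By (4.2) and Hölder's inequality, for large $N$,
$$\tfrac12\le\langle\partial_tu_N(t),h_N\rangle\le\|\partial_tu_N(t)\|_p\,\|h_N\|_{p'}\le\lambda_N^{o(1)}\|\partial_tu_N(t)\|_p.\tag{4.3}$$

Suppose that $(1+L)^{-s/2}e^{it\sqrt L}$ is bounded on $L^p$, where $s\ge0$. By conjugation, the same holds with $\cos(t\sqrt L)$ or $\sin(t\sqrt L)$ in place of the exponential. Since
$$\partial_tu_N(t)=\cos(t\sqrt L)f_{1,N}-\sin(t\sqrt L)\sqrt Lf_{0,N},$$
we obtain
$$\|\partial_tu_N(t)\|_p\le C\|(1+L)^{s/2}f_{1,N}\|_p+C\|\sqrt L(1+L)^{s/2}f_{0,N}\|_p.$$

The heat semigroup is contractive on $L^p$. Hence both $\mathcal A=L$ and $\mathcal A=1+L$ satisfy the moment inequality [10, §6.6]
$$\|\mathcal A^bf\|_p\le C\|f\|_p^{1-b/l}\|\mathcal A^lf\|_p^{b/l},\qquad0<b<l,\quad l\in\mathbb N.$$
The data are supported away from the boundary and in the Euclidean region. So integer powers of $L$ act on them as powers of $-\Delta$. Now (4.1) gives
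$$\|\partial_tu_N(t)\|_p\le\lambda_N^{s-n(1/p-1/2)+o(1)}.$$
Comparison with (4.3) forces $s\ge n(1/p-1/2)$. ∎

**Remark 4.1.** By (4.1) and (4.3), the estimate
$$\|\partial_tu(t)\|_p\le C\big(\|u(0)\|_{W^{s+1,p}}+\|\partial_tu(0)\|_{W^{s,p}}\big)$$
fails for $1\le p<2$ and $0\le s<n(1/p-1/2)$, even for smooth data with compact support in the interior. The loss is therefore unrelated to compatibility conditions at the boundary.

## 5 Loss of sparsity

*Proof of Theorem 1.4.* By time reversal we may take $t>0$. We use the solutions of Section 4 and write $\lambda=\lambda_N$.

Let $f$ be $f_{1,N}$ or a component of $\nabla f_{0,N}$. By (4.1),
$$\|f\|_1\le\lambda^{-1+o(1)},\qquad\|\Delta f\|_1\le\lambda^{1+o(1)},\qquad\|f\|_2\le\lambda^{o(1)}.$$
For $a<1$, insert a smooth annular frequency cutoff that equals $1$ on the spectra of the atoms of scale $a$. The second bound in (1.3) then gives
$$\sum_{a_\ell=a}|\langle f,\psi_\ell\rangle|\le Ca^{-5/4}\min\{\|f\|_1,\ a^2\|\Delta f\|_1\}.$$
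For $a=1$ the sum is at most $C\|f\|_1$. Summing over the dyadic scales, we obtain an $\ell^1$-norm of at most $\lambda^{1/4+o(1)}$. If the $K$ largest terms of a sequence $c$ are removed, the rest has $\ell^2$-norm at most $K^{-1/2}\|c\|_1$. This proves (1).

Since the frame is Parseval, (4.2) allows us to replace $\partial_tu_N(t)$ by $h_N$ in (2). Consider first the atoms whose spectra lie in the ball on which $\hat h_N$ tends to zero. Their coefficients tend to zero in $\ell^2$. Every other atom has $a_\ell\le\lambda^{-1+o(1)}$, so
$$|\langle h_N,\psi_\ell\rangle|\le\|h_N\|_\infty\|\psi_\ell\|_1\le\lambda^{-3/4+o(1)}.$$
Any $\lambda^{3/2-\varepsilon}$ of these coefficients have squared $\ell^2$-norm at most $\lambda^{-\varepsilon+o(1)}$. This proves (2).

Now let $1\le p<2$. By interpolation, the initial coefficients have $\ell^p$-norm at most $\lambda^{\frac12(1/p-1/2)+o(1)}$. After removal of its $K$ largest terms, a sequence $c$ has $\ell^2$-norm at most $K^{1/2-1/p}\|c\|_p$. By (2), the final coefficients therefore have $\ell^p$-norm at least $\frac12\lambda^{(3/2-\varepsilon)(1/p-1/2)}$ for large $N$. For $\varepsilon<1$, the ratio of the two norms tends to infinity. ∎

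## 6 Concluding remarks

A $C^\infty$ boundary preserves the propagation of the wavefront set, yet it can remove the entire gain that the parabolic decomposition provides in $L^p$. We close with one consequence and two questions that our construction does not settle.

- **Invariant spaces.** The Hardy spaces of [21, 11] are invariant under smooth wave propagation. They lie between two $L^p$-Sobolev spaces whose orders differ by (1.2). For the operators in Theorems 1.2 and 1.3 and $p\ne2$, no invariant space with these embeddings exists in the Sobolev scale of $L$, however its atoms are adapted to the boundary or the medium.
- **Convex and analytic boundaries.** Our domains are not convex, and the cascades accumulate where the boundary is flat to infinite order. We do not decide whether (1.2) holds for all convex domains or for all analytic boundaries.
- **The endpoint.** We determine the exponent $\sigma_p$, but make no claim about boundedness at $s=\sigma_p$.

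## A Appendix

### A.1 The Neumann condition

In the proof of Proposition 3.2, take $\varsigma=1$ for the mirrors. Let $d=x_2-\theta Y(x_1)$ and $\mathbf n=\nabla d/|\nabla d|$.

Consider a beam $\beta\in\mathcal B_j$ with $j\geq1$, and its parent $\beta'$. On the facet, their phases agree and have opposite normal derivatives, and the amplitudes agree by (3.3). The terms containing $F'$ therefore cancel in $\partial_{\mathbf n}U$. On station $j$ there remains
$$\partial_{\mathbf n}U=\lambda^{-1/2}\sum_{\beta\in\mathcal B_j}c_\beta\,F\big(\lambda(t-\Phi_\beta)\big),\qquad c_\beta=\partial_{\mathbf n}\big(a_\beta W_\beta+a^\flat_{\beta'}W_{\beta'}\big).$$

Regard the boundary values of $c_\beta$ and $\Phi_\beta$ as functions of $(x_1,x'')$. Let $\vartheta\in C_c^\infty(-1,1)$ satisfy $\vartheta(0)=1$, and subtract from $U$ the function
$$\lambda^{-1/2}\sum_{\beta\in\mathcal B_j}\frac{c_\beta}{|\nabla d|}\;d\;\vartheta(\lambda d)\,F\big(\lambda(t-\Phi_\beta)\big).$$
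The corrected function satisfies the Neumann condition exactly. The correction vanishes near all free times.

By (3.4), each summand has second derivatives $\lessapprox\lambda^{1/2}k^{-j/2}$. At each time it is supported where $0\le d\le1/\lambda$ and $|t-\Phi_\beta|\le1/\lambda$. This set has volume $O(\lambda^{-2})$, since $\partial_1\Phi_\beta\asymp1$. The additional residual in $L^2$ is thus
$$\lessapprox k^j\cdot\lambda^{1/2}k^{-j/2}\cdot\lambda^{-1}\le(k^m/\lambda)^{1/2}.$$
This tends to zero by the choice of $B$, and the rest of the proof is unchanged.

### A.2 The upper bound (1.1)

All operators in Theorems 1.2 and 1.3 have heat kernels with Gaussian upper bounds, relative to a doubling measure of dimension $n$. For the Dirichlet Laplacian this follows from domain monotonicity. For the metric it is the classical bound for uniformly elliptic operators. For the Neumann Laplacian see [9].

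Under this hypothesis, the multiplier theorem of Duong, Ouhabaz and Sikora [4, Theorem 3.1] states the following. If $b>n/2$, $1<q<\infty$, and $\varphi\in C_c^\infty(0,\infty)$ is nonzero, then
$$\|G(\sqrt L)\|_{q\to q}\le C\Big(|G(0)|+\sup_{R>0}\|\varphi\,G(R\,\cdot)\|_{W^{b,\infty}}\Big).$$

Decompose $(1+\tau^2)^{-s/2}e^{it\tau}$ smoothly into a part near $0$ and dyadic parts at $\tau\asymp\lambda\ge1$. The first part gives a bounded operator. A dyadic part has norm $O(\lambda^{b-s})$ on $L^q$ and $O(\lambda^{-s})$ on $L^2$. Interpolate, taking $b$ close to $n/2$ and $q$ close to $1$ or $\infty$. The resulting bounds on $L^p$ are summable whenever $s>n|1/p-1/2|$.
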